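\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Regularity of measurable conjugacies]{Regularity of measurable conjugacies of expanding group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider two volume-preserving smooth actions of a finitely generated group on closed manifolds, and suppose that both expand tangent planes of every intermediate dimension on average. This condition is $C^1$-open, and it occurs on every closed manifold of dimension at least two. We prove that every measurable isomorphism between the two actions is a $C^\infty$-diffeomorphism. Neither action is assumed to be algebraic or close to the other. We also prove that measurable conjugacies from affine actions of Zariski dense groups to their $C^1$-small perturbations are smooth, on nilmanifolds as well as on tori and quotients of simple groups.
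\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

A volume-preserving action of a group can be viewed as a smooth, a topological or a measurable dynamical system, and much of rigidity theory asks when a coarser structure determines a finer one. For a single diffeomorphism it rarely does. A perturbation of an Anosov diffeomorphism is topologically conjugate to it, but usually not smoothly. The measurable structure remembers even less. A volume-preserving smooth Anosov diffeomorphism is Bernoulli, so its only measurable invariant is entropy, and even the dimension of the manifold is lost.

Larger groups behave differently. For Anosov actions of higher rank abelian groups and lattices, smoothness of conjugacies is proved in \cite{FKS,RHW,BRHW}. Gorodnik, Hitchman and Spatzier \cite{GHS}, extending work of Cawley \cite{Ca}, showed that higher rank is not needed. They considered a finitely generated Zariski dense subgroup of $\SL_d(\mathbb{Z})$ acting on $\mathbb{T}^d$, or of a noncompact simple group $G$ acting on a compact quotient $G/\Lambda$. They proved that any homeomorphism conjugating such an action to a $C^1$-close smooth action is smooth. Their proof uses both the affine structure of one action and the continuity of the conjugacy.

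We show that both assumptions can be removed. What causes the regularity is expansion on average, and it is enough for the conjugacy to be measurable.

Fix a group $\Gamma$ and a probability measure $\nu$ on $\Gamma$ whose support $S$ is a finite generating set. Let $\check\nu$ be the image of $\nu$ under inversion. Manifolds are closed, and actions are of class $C^\infty$. Following \cite{BEFR}, an action $\alpha$ is \emph{uniformly expanding in dimension $j$} if for some $n$
$$
\int \log\big|\det (D\alpha(\gamma)|_V)\big|\,d\nu^{*n}(\gamma)>0
$$
for all $j$-dimensional subspaces $V$ of all tangent spaces. We call an action on a connected manifold $X$, $\dim X\ge 2$, \emph{totally expanding} if it preserves a smooth volume and is uniformly expanding in every dimension $0<j<\dim X$, for both $\nu$ and $\check\nu$. Volumes are normalized to have total mass one.

We state two consequences of the general result of Section \ref{s:main}.

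\begin{thm}\label{th:1}
Let $\alpha$ and $\beta$ be totally expanding actions of $\Gamma$ on $X$ and $Y$. Let $\Phi:X\to Y$ be a measurable map such that $\Phi\circ\alpha(\gamma)=\beta(\gamma)\circ\Phi$ almost everywhere for every $\gamma\in\Gamma$. Then $\Phi$ agrees almost everywhere with a constant map or with a $C^\infty$ covering map.

In particular, every measurable isomorphism between $\alpha$ and $\beta$ agrees almost everywhere with a $C^\infty$-diffeomorphism.
\end{thm}

Thus, within this class, the abstract measure-preserving action determines the manifold, its smooth structure and the smooth action.

The class is large. It is $C^1$-open among volume-preserving actions, and it contains the two families of actions from \cite{GHS} described above. By work of Potrie \cite{Po} and Elliott Smith \cite{ES}, uniform expansion in all dimensions is weak-$*$ dense among random walks by volume-preserving diffeomorphisms (see \cite[\S1]{DD}). Since it is also open, it can be imposed on $\nu$ and $\check\nu$ at once. Hence every closed connected manifold of dimension at least two carries a nonempty open set of totally expanding actions of some free group. For explicit uniformly expanding actions on surfaces see \cite{Ch}.

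The second consequence is a measurable version of the theorems of \cite{GHS}. The perturbation need not preserve a volume, and the statement includes nilmanifolds, which the method of \cite{GHS} does not reach. An affine map of $G/\Lambda$ is the composition of a translation and an automorphism. Its derivative is a constant automorphism of $\Lie(G)$.

\begin{thm}\label{th:2}
Let $G$ be a connected Lie group, $\Lambda$ a cocompact lattice, and $\alpha_0$ an affine action of $\Gamma$ on $X=G/\Lambda$. Assume that the Zariski closure of $D\alpha_0(\Gamma)$ is semisimple and that no nonzero vector of $\Lie(G)$ has a bounded orbit. Let $\alpha_1$ be an action sufficiently $C^1$-close to $\alpha_0$. Let $\Phi:X\to X$ be measurable and injective on a set of full Haar measure, and suppose that $\Phi\circ\alpha_0(\gamma)=\alpha_1(\gamma)\circ\Phi$ almost everywhere for every $\gamma$. Then $\Phi$ agrees almost everywhere with a $C^\infty$-diffeomorphism.
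\end{thm}

Theorem \ref{th:1} bears on von Neumann's isomorphism problem. Measurable isomorphism is not a Borel relation for smooth area-preserving diffeomorphisms of $\mathbb{T}^2$ \cite{FW}, nor for abstract ergodic actions of a nonamenable group \cite{GL}. For totally expanding actions the problem has a positive answer.

\begin{cor}\label{cor}
\begin{enumerate}
\item[(i)] The group of measure-preserving automorphisms commuting with a totally expanding action is finite.
\item[(ii)] On the space of totally expanding actions of $\Gamma$ on $(X,\vol)$, with the $C^\infty$-topology, measurable isomorphism is a closed equivalence relation. Hence it admits a real-valued Borel complete invariant.
\end{enumerate}
\end{cor}

Rigidity of measurable isomorphisms is familiar when both systems are algebraic. It was proved by Ratner for horocycle flows \cite{Ra1} and by Katok, Katok and Schmidt for commuting toral automorphisms \cite{KKS}. For Zariski dense groups it follows by applying the theorem of Benoist and Quint \cite{BQ} to the graph. Among non-algebraic systems, results of this type are known for relatives of horocycle flows \cite{Ra2,FO}. We know of no earlier result of this kind for an open set of volume-preserving actions of a free group, even on a surface.

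Expansion on average has mainly been used to study a single action. It leads to classification of stationary measures \cite{BRH,Ch,BEFR,BZ,BEFR2} and to ergodicity and spectral gap \cite{DK,DD,DDZ}. In higher dimensions, the classification and ergodicity theorems among these assume nonzero Lyapunov exponents or a uniform gap. We assume neither. In a different direction, Brown and Shi \cite{BS} construct smooth conjugacies for random Anosov maps whose exponents agree with those of an affine model.

Our argument uses no invariant manifolds. We write a displacement of length $r$ in $X$ as a sum of boundedly many vectors, each of which is contracted to length $r^{1+\eps}$ by some element of $\Gamma$. The increment of $\Phi$ along such a vector is then small in the directions of $Y$ which that element does not contract. We do this in $k$ independent ways, so that all directions of $Y$ are accounted for. As a result, the $k$-th differences of $\Phi$ at scale $r$ are as small as its first differences at scale $r^{1+\eps}$. This improves both the size of the differences and the measure of the set where the estimate fails. The first gain gives differentiability almost everywhere, and the second removes the exceptional set.

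Some hypothesis on each of the two actions is necessary. The volume-preserving blow-ups of Katok and Lewis \cite{KL} are measurably isomorphic to the linear action of $\SL_d(\mathbb{Z})$ on $\mathbb{T}^d$ but are not topologically conjugate to it.

\section{Main result}\label{s:main}

Let $\alpha$ be an action of $\Gamma$ on a connected manifold $X$ of dimension $m$, and let $\beta$ be an action on a manifold $Y$ of dimension $m'$. We write $\gamma x$ and $\gamma y$ for the two actions. We use the same notation for the induced actions on vectors, covectors and their exterior powers. Thus $\gamma\xi=\xi\circ (D\alpha(\gamma)_x)^{-1}$ for $\xi\in T_x^*X$.

\begin{defin}
For $0\le j\le m$, put
$$
\chi_j(\alpha,\nu)=\lim_{n\to\infty}\frac1n\min_{\theta}\int\log\|\gamma\theta\|\,d\nu^{*n}(\gamma),
$$
where $\theta$ runs over the decomposable unit vectors of $\wedge^jTX$. Define $\chi_j^*(\alpha,\nu)$ in the same way using $\wedge^jT^*X$.
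\end{defin}

The minima form a superadditive sequence, so the limit exists and equals the supremum over $n$. It is independent of the Riemannian metric and lower semicontinuous in the $C^1$-topology. Uniform expansion in dimension $j$ means that $\chi_j>0$. If $\alpha$ preserves a smooth volume, then $\chi_0=\chi_m=0$ and $\chi_j^*=\chi_{m-j}$.

\begin{mainthm}
Suppose that $\alpha$ preserves a smooth volume, and that $\chi_1^*(\alpha,\nu)>0$ and $\chi_1^*(\alpha,\check\nu)>0$. Then there exists $\eta=\eta(\alpha,\nu)>0$ with the following property. Let $\beta$ be an action such that
\begin{itemize}
\item $\chi_1(\beta,\nu)>0$,
\item $\chi_j^*(\alpha,\nu)+\chi_j(\beta,\nu)>-\eta$ for $1\le j\le\min(m,m')$.
\end{itemize}
Then every measurable map $\Phi:X\to Y$ satisfying
$$
\Phi(\gamma x)=\gamma\Phi(x)\quad\text{for all $\gamma\in\Gamma$ and almost all $x\in X$}
$$
agrees almost everywhere with a $C^\infty$-map.
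\end{mainthm}

\begin{remark}
The hypothesis on $\check\nu$ is used only in Lemma \ref{l:gap}, and the hypothesis involving $\eta$ only in Proposition \ref{p:tail}. If $\Phi$ is continuous, both can be dropped, as can the invariant volume (Theorem \ref{th:cont}).
\end{remark}

\begin{remark}
The manifold $Y$ may be a finite set, in which case the conditions on $\beta$ are void. Taking $\Phi$ to be the indicator function of an invariant set shows that $\alpha$ is ergodic. Compare \cite{DDZ,BEFR2}, where ergodicity is derived from gap conditions on $\nu$.
\end{remark}

Theorems \ref{th:1} and \ref{th:2} and Corollary \ref{cor} are deduced in Section \ref{s:app}.

\begin{proof}[Outline of the proof of the Main Theorem]
Lusin's theorem and an essential spectral gap show that $\Phi$ satisfies a H\"older estimate at each scale outside a polynomially small set (Sections \ref{s:exp} and \ref{s:holder}). The main estimate improves both exponents for differences of high order (Section \ref{s:key}). Iterating it, we find that $\Phi$ has an approximate derivative almost everywhere (Section \ref{s:diff}). The hypothesis on exterior powers shows that this derivative is large only on a very small set (Section \ref{s:tail}). A second iteration of the main estimate then gives continuity (Section \ref{s:cont}), and a uniform version of the estimate gives smoothness (Section \ref{s:end}).
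\end{proof}

\section{Proof of the Main Theorem}

We choose the metric on $X$ so that its volume is the invariant probability measure. We embed $Y$ in some $\R^q$, give it the induced metric, and regard $\Phi$ as a bounded Borel map to $\R^q$. Let $X_0\subset X$ be an invariant set of full measure on which $\Phi$ is equivariant.

Let $\pi$ be the nearest point projection from a tubular neighborhood onto $Y$, and put $f_\gamma=\beta(\gamma)\circ\pi$. For $y\in Y$ we have $(Df_\gamma)_y=\gamma\pi_y$, where $\pi_y$ is the orthogonal projection onto $T_yY$. By the chain rule, for $\gamma\in S^n$ the $C^l$-norms of $\alpha(\gamma^{\pm1})$ and $f_{\gamma^{\pm1}}$ are at most $e^{O(n)}$.

Implied constants in exponents depend only on the actions, on $\nu$ and on the order $l$ of the derivatives involved. Multiplicative constants, including those in $\ll$, may also depend on $\Phi$, on a chart and on fixed exponents. They never depend on $n$, on the scale $r$, or on the points and vectors under consideration.

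\subsection{Consequences of expansion}\label{s:exp}

The first lemma is a standard application of Margulis functions, as in \cite{EM,DK}.

\begin{lemma}\label{l:ld}
Suppose that $\chi_1^*(\alpha,\nu)>0$ and $\chi_1(\beta,\nu)>0$. There exist $\lambda,t_0>0$ such that the following hold for all large $n$, when $\gamma$ has law $\nu^{*n}$.
\begin{enumerate}
\item[(i)] If $u$ is a unit vector of $T^*X$ or of $TY$, then $\|\gamma u\|<2e^{\lambda n}$ with probability at most $e^{-\lambda n}$.
\item[(ii)] If $y,y'\in Y$ and $|\gamma y-\gamma y'|\le t_0$ with probability at least $1/2$, then $|y-y'|\le e^{-\lambda n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $n_0$ with $\int\log\|\gamma u\|\,d\nu^{*n_0}\ge1$ for all unit $u$. The integrand is bounded, so $\int\|\gamma u\|^{-\delta}d\nu^{*n_0}\le1-\delta/2$ for small $\delta>0$. By iteration, $\int\|\gamma u\|^{-\delta}d\nu^{*n}$ decays exponentially, uniformly in $u$. Markov's inequality gives (i).

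Put $V(y,y')=|y-y'|^{-\delta}$. For $\gamma\in S^{n_0}$ and $y'$ near $y$, the ratio $|\gamma y-\gamma y'|/|y-y'|$ is uniformly close to $\|\gamma u\|$, where $u$ is the unit vector pointing from $y$ to $y'$. Hence
$\int V(\gamma y,\gamma y')\,d\nu^{*n_0}\le(1-\delta/4)V(y,y')+C$ for all $y\neq y'$. Iterating, we obtain $C_1,\lambda'>0$ with
$$
\int V(\gamma y,\gamma y')\,d\nu^{*n}\le C_1\big(e^{-\lambda' n}V(y,y')+1\big).
$$
Choose $t_0$ with $t_0^{-\delta}\ge4C_1$. Under the assumption of (ii) the left side is at least $2C_1$, so $V(y,y')\ge e^{\lambda' n}$.
\end{proof}

For a measurable set $E\subset X$, put
$$
E_n=\big\{x\in X:\ \nu^{*n}\{\gamma:\gamma x\in E\}\ge 9/10\big\}.
$$
The next lemma rests on the essential spectral gap of DeWitt and Dolgopyat \cite{DD}. We include a short proof of the case that we need.

\begin{lemma}\label{l:gap}
There exist $\kappa,\delta_0>0$, depending only on $\alpha$ and $\nu$, such that $\vol(X\setminus E)<\delta_0$ implies $\vol(X\setminus E_n)\ll e^{-\kappa n}$. Moreover, every invariant measurable function on $X$ takes finitely many values outside a null set.
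\end{lemma}

\begin{proof}
Let $Pu(x)=\sum_{s}\nu(s)u(sx)$, a contraction of $L^2(X)$. We claim that $P-z$ is Fredholm when $|z|=1$. Suppose it is not. Since it is a limit of invertible operators, it is then not semi-Fredholm. So there are unit vectors $u_i$ tending weakly to zero with $(P-z)u_i\to0$. We have
\begin{equation}\label{eq:convex}
\sum_s\nu(s)\|u_i\circ s-zu_i\|^2=2-2\,\mathrm{Re}\langle Pu_i,zu_i\rangle\to0.
\end{equation}
After passing to a subsequence, $(u_i)$ has a microlocal defect measure \cite{Ge}. This is a probability measure $\mu$ on the cosphere bundle such that $\langle Bu_i,u_i\rangle$ tends to the $\mu$-integral of the principal symbol of $B$, for every classical pseudodifferential operator $B$ of order zero. By \eqref{eq:convex} and the naturality of principal symbols, $\mu$ is $\Gamma$-invariant. Therefore
$$
\gamma\mapsto\int\log(\|\gamma\xi\|/\|\xi\|)\,d\mu(\xi)
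$$
is a homomorphism $\Gamma\to\R$. Its averages over $\nu^{*n}$ and $\check\nu^{*n}$ have sum zero, and yet both are positive for large $n$. This proves the claim.

It follows that the spectrum of $P$ on the unit circle consists of finitely many isolated eigenvalues of finite multiplicity. By the identity in \eqref{eq:convex}, the corresponding eigenfunctions satisfy $u\circ s=zu$ for $s\in S$, so they are eigenfunctions of $P^*$ as well. Let $\Pi$ be the orthogonal projection onto their span. Then $\ker\Pi$ is $P$-invariant, and $\|P^n(1-\Pi)\|\ll e^{-\kappa n/2}$ for some $\kappa>0$.

The space of invariant $L^2$-functions is finite-dimensional, which gives the last assertion. Applying that assertion to $|u|$, we see that the eigenfunctions above are bounded. Hence, for $v=1_{X\setminus E}$,
$$
\|P^n\Pi v\|_\infty\le\|\Pi v\|_\infty\ll\vol(X\setminus E).
$$
If $\delta_0$ is small, the left side is less than $1/20$. Then $|P^n(1-\Pi)v|>1/20$ almost everywhere outside $E_n$, and Chebyshev's inequality finishes the proof.
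\end{proof}

\subsection{Measurable implies H\"older in measure}\label{s:holder}

In a coordinate chart of $X$ we write $\tau_wu(x)=u(x+w)$ and $\Delta_w=\tau_w-1$ for $w\in\R^m$.

\begin{defin}
Let $l\ge1$ be an integer and $a,c>0$. We write $\Phi\in\cH^l(a,c)$ if for every chart and every compact subset $K$ of it there exists $C$ such that
$$
\vol\big\{x\in K:\ |\Delta_{w_1}\cdots\Delta_{w_l}\Phi(x)|>Cr^a\big\}\le Cr^c
$$
for all small $r$ and all vectors $w_1,\dots,w_l$ of length at most $r$. We write $\Phi\in\cH^l(a)$ if this holds for some $c>0$.
\end{defin}

\begin{lemma}\label{l:good}
We have $\Phi\in\cH^1(a,c)$ if and only if for all small $\rho$ there is a set $G_\rho\subset X_0$ such that $\vol(X\setminus G_\rho)\ll\rho^c$ and
$$
|\Phi(x)-\Phi(x')|\ll\rho^a\quad\text{for all $x,x'\in G_\rho$ with $d(x,x')\le\rho$.}
$$
\end{lemma}

\begin{proof}
Sufficiency is clear. Suppose that $\Phi\in\cH^1(a,c)$. By Fubini's theorem in a finite atlas, for a suitable $C$ the sets
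$$
Z_x=\{z\in B(x,2\rho):\ |\Phi(z)-\Phi(x)|>C\rho^a\}
$$
satisfy $\int\vol(Z_x)\,dx\ll\rho^{m+c}$. Let $G_\rho$ consist of the $x\in X_0$ for which $\vol(Z_x)$ is less than half the minimal volume of a $\rho$-ball. Its complement has measure $\ll\rho^c$. If $x,x'\in G_\rho$ and $d(x,x')\le\rho$, some point of $B(x,\rho)$ lies outside $Z_x\cup Z_{x'}$. Hence $|\Phi(x)-\Phi(x')|\le2C\rho^a$.
\end{proof}

\begin{prop}\label{p:start}
We have $\Phi\in\cH^1(a)$ for some $a>0$.
\end{prop}

\begin{proof}
By Lusin's theorem, $\Phi$ is continuous on a compact set $E\subset X_0$ with $\vol(X\setminus E)<\delta_0$. Choose $\rho_0$ so that points of $E$ at distance at most $\rho_0$ have images at distance at most $t_0$. Let $e^{C}>1$ be a Lipschitz constant for the maps $\alpha(s)$, $s\in S$.

Suppose that $x,x'\in E_n$ and $d(x,x')\le\rho_0e^{-Cn}$. With probability at least $4/5$, both $\gamma x$ and $\gamma x'$ lie in $E$, and then $|\gamma\Phi(x)-\gamma\Phi(x')|\le t_0$. By Lemma \ref{l:ld}(ii), $|\Phi(x)-\Phi(x')|\le e^{-\lambda n}$. Lemmas \ref{l:gap} and \ref{l:good} now give $\Phi\in\cH^1(\lambda/C,\kappa/C)$.
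\end{proof}

\subsection{Differences of higher order}\label{s:key}

We first select a bounded number of group elements which work at all points of $X$ and $Y$ simultaneously.

\begin{lemma}\label{l:split}
Suppose that $\chi_1^*(\alpha,\nu)>0$ and $\chi_1(\beta,\nu)>0$. There exist an integer $k\ge2$ and $\eps_1>0$ with the following property. Let $0<\eps\le\eps_1$, let $K$ be a closed ball in a chart, and let $r$ be sufficiently small. Then there exist $n$ with $e^n\le r^{-O(\eps)}$, elements $\gamma_{ij}\in S^n$, and smooth matrix functions $A_{ij}$ on $K$, for $1\le i,j\le k$, such that:
\begin{enumerate}
\item[(i)] $\sum_jA_{ij}=\mathrm{id}$ for every $i$, and $\|A_{ij}\|_{C^1}\le r^{-O(\eps)}$.
\item[(ii)] If $x\in K$, $|z-x|\le r^{3/4}$ and $|w|\le r$, then
$$
d\big(\gamma_{ij}z,\ \gamma_{ij}(z+A_{ij}(x)w)\big)\le r^{1+\eps}.
$$
\item[(iii)] For every map $\sigma:\{1,\dots,k\}\to\{1,\dots,k\}$ and every $v\in TY$,
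$$
\max_i\|\gamma_{i\sigma(i)}v\|\ge\|v\|.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=\lceil2\eps\lambda^{-1}\log(1/r)\rceil$, and choose the $\gamma_{ij}$ independently with law $\nu^{*n}$. We claim that with positive probability (iii) holds and
\begin{equation}\label{eq:rows}
\max_j\|\gamma_{ij}\xi\|\ge e^{\lambda n}\|\xi\|\quad\text{for all $i$ and all $\xi\in T^*X$.}
\end{equation}
For $\gamma\in S^n$, the function $u\mapsto\|\gamma u\|$ is $e^{O(n)}$-Lipschitz on the unit sphere bundles of $T^*X$ and $TY$. So it suffices that each of the maxima be at least $2e^{\lambda n}$ on a net of cardinality $e^{O(n)}$, which does not depend on $k$. Each maximum involves $k$ independent elements. By Lemma \ref{l:ld}(i), the probability of failure is at most $(k+k^k)e^{O(n)}e^{-k\lambda n}$. For a suitable fixed $k$ this tends to zero as $n\to\infty$, which proves the claim.

Let $Q_{ij}(x)$ be the matrix of the quadratic form $\xi\mapsto\|\gamma_{ij}\xi\|^2$ on $T_x^*X$ in the given coordinates. Its inverse is the matrix of $w\mapsto\|\gamma_{ij}w\|^2$ on $T_xX$. Put
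$$
Q_i=\sum_jQ_{ij},\qquad A_{ij}=Q_{ij}Q_i^{-1}.
$$
Then (i) holds. By \eqref{eq:rows}, $\|Q_i^{-1}\|\ll e^{-2\lambda n}\le r^{4\eps}$. For $w\in T_xX$ and $\xi=Q_i^{-1}w$ we obtain
$$
\|\gamma_{ij}A_{ij}w\|^2=\langle Q_{ij}\xi,\xi\rangle\le\langle Q_i\xi,\xi\rangle=\langle w,Q_i^{-1}w\rangle\ll r^{4\eps}|w|^2 .
$$
Moving the base point of the vector $A_{ij}(x)w$ by $O(r^{3/4})$ changes the length of its image by at most $r^{7/4-O(\eps)}$. So the distance in (ii) is $\ll r^{1+2\eps}+r^{7/4-O(\eps)}$, which gives (ii) for small $\eps_1$.
\end{proof}

If $w=w_{i1}+\dots+w_{ik}$, then
\begin{equation}\label{eq:tele}
\Delta_{w}=\sum_{j=1}^k\tau_{w_{i1}+\dots+w_{i,j-1}}\Delta_{w_{ij}}.
\end{equation}
We will multiply $k$ identities of this form and use each factor to control a different part of $\Phi$. This use of commuting differences is borrowed from the classical proof of the Darmois--Skitovich theorem. The following proposition is the main estimate of the paper.

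\begin{prop}\label{p:key}
There exists $\eps_0\in(0,1)$ such that for $0<a\le1$, $c>0$ and $0<\eps\le\eps_0a$,
$$
\Phi\in\cH^1(a,c)\quad\Longrightarrow\quad\Phi\in\cH^k\big((1+\eps)a,\,(1+\eps)c\big).
$$
\end{prop}

\begin{proof}
We may assume that $K$ is a closed ball. Fix $w_1,\dots,w_k$ of length at most $r$, and take $\gamma_{ij}$ and $A_{ij}$ from Lemma \ref{l:split}. Put $\rho=r^{1+\eps}$, and let $G_\rho$ be as in Lemma \ref{l:good}. For $I\subset\{1,\dots,k\}^2$, define
$$
z_I(x)=x+\sum_{(i,j)\in I}A_{ij}(x)w_i .
$$
By Lemma \ref{l:split}(i), $z_I$ is $C^1$-close to the identity on $K$, and hence uniformly bi-Lipschitz. The maps $\alpha(\gamma_{ij})$ preserve volume. Therefore, outside a subset of $K$ of measure $\ll\rho^c$,
$$
\gamma_{ij}z_I(x)\in G_\rho\quad\text{for all $i$, $j$ and $I$.}
$$
Fix such a point $x$. We have to show that $|\Delta_{w_1}\cdots\Delta_{w_k}\Phi(x)|\ll\rho^a$.

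Put $y=\Phi(x)$ and $w_{ij}=A_{ij}(x)w_i$, and regard the $w_{ij}$ as constant vectors. Let $z=z_I(x)$ and $(i,j)\notin I$. By Lemma \ref{l:split}(ii) and equivariance,
\begin{equation}\label{eq:edge}
|\gamma_{ij}\Phi(z+w_{ij})-\gamma_{ij}\Phi(z)|\ll\rho^a .
\end{equation}
Applying $\gamma_{ij}^{-1}$ and adding the elements of $I$ one at a time, we get
\begin{equation}\label{eq:near}
|\Phi(z_I(x))-y|\le r^{a-O(\eps)}\quad\text{for all $I$.}
\end{equation}

By \eqref{eq:tele}, $\Delta_{w_1}\cdots\Delta_{w_k}$ is the sum, over all maps $\sigma$, of the operators
$$
\cD=\prod_{i=1}^k\tau_{w_{i1}+\dots+w_{i,\sigma(i)-1}}\Delta_{w_{i\sigma(i)}}.
$$
Fix $\sigma$, and put $v=\pi_y\cD\Phi(x)\in T_yY$. The operator $\cD$ annihilates constants, and its value at $x$ involves only the points $z_I(x)$. So \eqref{eq:near} and Taylor's formula for $f_\gamma$ at $y$ give
\begin{equation}\label{eq:lin}
\cD(f_\gamma\circ\Phi)(x)=\gamma v+O(r^{2a-O(\eps)})\quad\text{for $\gamma\in S^n\cup\{e\}$.}
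\end{equation}
If $\eps_0$ is small, the error is $\ll\rho^a$. For $\gamma=\gamma_{i\sigma(i)}$, the left side of \eqref{eq:lin} is a signed sum of $2^{k-1}$ differences of the form \eqref{eq:edge}. Hence $\|\gamma_{i\sigma(i)}v\|\ll\rho^a$ for every $i$, and Lemma \ref{l:split}(iii) gives $\|v\|\ll\rho^a$. Finally, \eqref{eq:lin} with $\gamma=e$ shows that $|\cD\Phi(x)|\ll\rho^a$. Summing over $\sigma$ completes the proof.
\end{proof}

\subsection{H\"older in measure implies differentiable almost everywhere}\label{s:diff}

To return to differences of low order we use a version of Marchaud's inequality.

\begin{lemma}\label{l:marchaud}
If $\Phi\in\cH^{l+1}(b)$ with $l\ge1$, then $\Phi\in\cH^l(b')$ for all $0<b'<\min(b,l)$.
\end{lemma}

\begin{proof}
Suppose that $\Phi\in\cH^{l+1}(b,c)$. Since $\Delta_{2w}=\Delta_w(2+\Delta_w)$, the operator
$$
\Delta_{w_1}\cdots\Delta_{w_l}-2^{-l}\Delta_{2w_1}\cdots\Delta_{2w_l}
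$$
is a fixed linear combination of translates, by $O(r)$, of differences of order $l+1$ with steps among the $w_i$. Fix a small $\delta>0$, and choose $J$ so that $2^Jr$ is comparable to $r^\delta$. Apply the identity at the scales $2^jr$ with $0\le j<J$. Since $\Phi$ is bounded, we obtain
$$
|\Delta_{w_1}\cdots\Delta_{w_l}\Phi(x)|\ll2^{-lJ}+\sum_{j<J}2^{-lj}(2^jr)^b\ll J\,r^{\min(b,\,l(1-\delta))}
$$
outside a set of measure $\ll\sum_{j<J}(2^jr)^c\ll r^{\delta c}$. As $J\ll\log(1/r)$ and $\delta$ is arbitrary, the lemma follows.
\end{proof}

For a linear map $L:T_xX\to T_yY$, write $\gamma L=D\beta(\gamma)_y\,L\,(D\alpha(\gamma)_x)^{-1}$.

\begin{prop}\label{p:diff}
At almost every $x$, the map $\Phi$ has an approximate derivative $L(x):T_xX\to T_{\Phi(x)}Y$, and $L(\gamma x)=\gamma L(x)$ for all $\gamma$. There exist $b>1$ and $c_0>0$ such that, on a compact subset of a chart and for $|w|\le r$,
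\begin{equation}\label{eq:taylor}
|\Delta_w\Phi(x)-L(x)w|\ll r^b\quad\text{outside a set of measure $\ll r^{c_0}$.}
\end{equation}
\end{prop}

\begin{proof}
Let $a_*$ be the supremum of the $a\le1$ with $\Phi\in\cH^1(a)$. It is positive by Proposition \ref{p:start}. Choose $a<a_*$ so that $b_1=(1+\eps_0a)a$ exceeds $a_*$. Note that $b_1<2$. By Proposition \ref{p:key} and Lemma \ref{l:marchaud}, we have $\Phi\in\cH^2(b)$ for all $b<b_1$, and $\Phi\in\cH^1(a')$ for all $a'<\min(b_1,1)$. This forces $a_*=1$. Hence $\Phi\in\cH^2(b,c_0)$ for some $b>1$ and $c_0>0$.

Put $D_j(x,w)=2^j\Delta_{2^{-j}w}\Phi(x)$. For $|w|\le r$,
\begin{equation}\label{eq:cauchy}
|D_j(x,w)-D_{j+1}(x,w)|=2^j|\Delta^2_{2^{-j-1}w}\Phi(x)|\ll2^{-j(b-1)}r^b
\end{equation}
outside a set of measure $\ll(2^{-j}r)^{c_0}$. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $x$ the sequence $D_j(x,w)$ converges for almost every $w$.

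Let $K_N$ be the set of $x\in K$ with the following property: for every $j\ge N$, the inequality $|D_j(x,w)|\le N$ fails on a proportion less than $2^{-m-1}$ of the unit ball. These sets increase to a set of full measure in $K$. Suppose that $x,x'\in K_N$ and $2^{-j-2}<|x-x'|\le2^{-j-1}$ with $j\ge N$. Then the ball of radius $2^{-j-1}$ about $x$ contains a point whose image is within $N2^{-j}$ of both $\Phi(x)$ and $\Phi(x')$. So $\Phi$ is Lipschitz on $K_N$.

Extend $\Phi|_{K_N}$ to a Lipschitz map and apply Rademacher's theorem. This shows that $\Phi$ has an approximate derivative $L$ almost everywhere, and that $D_j(\cdot,w)\to L(\cdot)w$ in measure for every $w$. The chain rule shows that $L$ is tangent to $Y$ and equivariant. Summing \eqref{eq:cauchy} over $j\ge0$ gives \eqref{eq:taylor}.
\end{proof}

\subsection{Size of the derivative}\label{s:tail}

For a linear map $L:T_xX\to T_yY$ and a parameter $A>0$, define
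$$
\varphi(L)=\max_{0\le j\le\rank L}\big(\log\|\wedge^jL\|-Aj(m-j)\big).
$$
The term with $j=0$ is zero. The weights are modelled on those of Eskin, Margulis and Mozes \cite{EMM}. Note that $\|L\|\le e^{\varphi(L)+Am}$, and that $|\varphi(\gamma L)-\varphi(L)|$ is bounded in terms of $\gamma$ alone.

\begin{lemma}\label{l:drift}
Fix $n_0\ge1$, and let $A$ be sufficiently large in terms of the $C^1$-norms of $\alpha(\gamma)^{\pm1}$ and $\beta(\gamma)^{\pm1}$, $\gamma\in S^{n_0}$. Suppose that the maximum defining $\varphi(L)$ is attained at $j\ge1$. Then there are decomposable unit vectors $\zeta\in\wedge^jT_x^*X$ and $\theta\in\wedge^jT_yY$ such that
$$
\varphi(\gamma L)\ge\varphi(L)+\log\|\gamma\zeta\|+\log\|\gamma\theta\|-1\quad\text{for all $\gamma\in S^{n_0}$.}
$$
\end{lemma}

\begin{proof}
Let $s_1\ge s_2\ge\cdots$ be the singular values of $L$, extended by zeros. We have $s_{j+1}\le e^{-2A}s_j$. This is trivial if $j=\rank L$. Otherwise it follows by comparing the $j$-th term with the average of its two neighbors. Therefore
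$$
\wedge^jL=\|\wedge^jL\|\,(\zeta\otimes\theta+R),\qquad\|R\|\le e^{-2A},
$$
where $\zeta$ and $\theta$ are the exterior products of the first $j$ singular directions. For large $A$ this gives
$\|\wedge^j(\gamma L)\|\ge\frac12\|\wedge^jL\|\,\|\gamma\zeta\|\,\|\gamma\theta\|$, and the lemma follows.
\end{proof}

We now fix the constant of the Main Theorem as $\eta=\kappa/(8m)$, with $\kappa$ from Lemma \ref{l:gap}.

\begin{prop}\label{p:tail}
We have $\vol\{x:\|L(x)\|>t\}\ll t^{-4m}$ for $t\ge1$.
\end{prop}

\begin{proof}
By the second hypothesis on $\beta$, there exists $n_0$ such that
$$
\int(\log\|\gamma\zeta\|+\log\|\gamma\theta\|)\,d\nu^{*n_0}\ge1-\eta n_0
$$
for all $1\le j\le\min(m,m')$ and all decomposable unit $\zeta$, $\theta$ of degree $j$. Take $A$ from Lemma \ref{l:drift}. Then
$$
\int\varphi(\gamma L)\,d\nu^{*n_0}\ge\varphi(L)-\eta n_0
$$
for every $L$. When the maximum is attained at $j=0$, this holds because $\varphi\ge0$.

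Along the random walk with steps of law $\nu^{*n_0}$, the function $\varphi$ has bounded increments. Apply Chebyshev's inequality to its martingale part. We find that for all large multiples $n$ of $n_0$, uniformly in $L$,
$$
\nu^{*n}\{\gamma:\ \varphi(\gamma L)\ge\varphi(L)-2\eta n\}\ge1/2 .
$$
Choose $R_0$ so that the set $E=\{x:\varphi(L(x))\le R_0\}$ has complement of measure less than $\delta_0$. Since $L(\gamma x)=\gamma L(x)$, we get $\varphi(L(x))\le R_0+2\eta n$ for almost every $x\in E_n$. Thus $\|L(x)\|\ll e^{2\eta n}$ outside a set of measure $\ll e^{-\kappa n}=e^{-8m\eta n}$, as required.
\end{proof}

\subsection{Removal of the exceptional set}\label{s:cont}

Lemma \ref{l:marchaud} passes to larger scales, and so it enlarges the exceptional set. The next lemma passes to smaller scales instead.

\begin{lemma}\label{l:improve}
Put $\eps=\eps_0/2$. Let $0<t\le1/4$ and $c>0$, and set
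$$
\delta=\min\Big(\frac{\eps}{2k},\frac{\eps c}{1+c}\Big).
$$
If $\Phi\in\cH^1(1-t,c)$, then $\Phi\in\cH^1\big(1-(1+\delta)t,\,(1+\delta)c\big)$.
\end{lemma}

\begin{proof}
Put $a=1-t$. Let $|w|\le r$, $T=\lceil r^{-\delta}\rceil$ and $u=w/T$, and consider the sequence $g(i)=\Delta_u\Phi(x+iu)$. Its differences of order $k-1$ are the values $\Delta_u^k\Phi(x+iu)$. By Proposition \ref{p:key} and by the hypothesis, respectively,
\begin{align*}
|\Delta_u^k\Phi(x+iu)|&\ll r^{(1+\eps)a}&&\text{for $0\le i\le kT$,}\\
|g(hT)|&\ll(r/T)^a&&\text{for $h=0,\dots,k-2$,}
\end{align*}
outside a set of $x$ of measure $\ll Tr^{(1+\eps)c}+(r/T)^c\ll r^{(1+\delta)c}$.

Fix $x$ outside this set. Let $p$ be the polynomial of degree at most $k-2$ which agrees with $g$ at $0,\dots,k-2$. Summing the first estimate $k-1$ times gives $|g-p|\ll T^{k-1}r^{(1+\eps)a}$ on $\{0,\dots,kT\}$. Lagrange interpolation of $p$ at the points $hT$ then gives
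$$
|g(i)|\ll(r/T)^a+T^{k-1}r^{(1+\eps)a}\quad\text{for $0\le i\le T$.}
$$
Since $\Delta_w\Phi(x)=\sum_{i<T}g(i)$ and $k\delta\le\eps a$, we conclude that
$$
|\Delta_w\Phi(x)|\ll r^aT^{t}+T^kr^{(1+\eps)a}\ll r^{1-(1+\delta)t}.
$$
\end{proof}

\begin{prop}\label{p:cont}
The map $\Phi$ agrees almost everywhere with a continuous map.
\end{prop}

\begin{proof}
By \eqref{eq:taylor} and Proposition \ref{p:tail}, we have $\Phi\in\cH^1(1-t,4mt)$ for small $t>0$. As long as $t\le1/4$, Lemma \ref{l:improve} allows us to replace $t$ by $(1+\delta)t$. Here $\delta\le1$, and $\delta$ does not decrease from one step to the next. After finitely many steps $1/4<t\le1/2$. Hence $\Phi\in\cH^1(1/2,c)$ for some $c>m$.

Take the corresponding sets $G_\rho$ from Lemma \ref{l:good}, and put $F_j=\bigcap_{i\ge j}G_{2^{-i}}$. The sets $F_j$ increase to a set $F$ of full measure. Since $\vol(X\setminus F_j)\ll2^{-jc}$ and $c>m$, for large $j$ the set $F_j$ meets every ball of radius $2^{-j-2}$.

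Given $x\in F$, choose $x_j\in F_j$ within $2^{-j-2}$ of $x$, with $x_j=x$ as soon as $x\in F_j$. The points $x_j$ and $x_{j+1}$ lie in $G_{2^{-j-1}}$ and are at distance at most $2^{-j-1}$. Summing over scales gives $|\Phi(x)-\Phi(x_j)|\ll2^{-j/2}$. If $x'\in F$ and $d(x,x')\le2^{-j-1}$, then $d(x_j,x_j')\le2^{-j}$, and so $|\Phi(x)-\Phi(x')|\ll2^{-j/2}$. Thus $\Phi$ is uniformly continuous on $F$.
\end{proof}

\subsection{Completion of the proof of the Main Theorem}\label{s:end}

The continuous map given by Proposition \ref{p:cont} is equivariant everywhere. So the Main Theorem follows from the next result, in which no invariant volume is assumed.

\begin{thm}\label{th:cont}
If $\chi_1^*(\alpha,\nu)>0$ and $\chi_1(\beta,\nu)>0$, then every continuous equivariant map $\Phi:X\to Y$ is $C^\infty$.
\end{thm}

We use the classical description of H\"older spaces by differences \cite[\S\S2.5.12, 3.4.2]{Tr}. If $u$ is continuous, $h>b$ is an integer, and $|\Delta_w^hu|\ll|w|^b$ locally uniformly, then $u$ is locally of class $C^s$ for every $s<b$.

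\begin{proof}
The argument of Proposition \ref{p:start} with $E=X$ shows that $\Phi$ is H\"older. Suppose that $s_*=\sup\{s:\Phi\in C^s\}$ is finite. Fix an integer $l\ge s_*+1$, and let $\eps>0$ be small in terms of $l$ and $s_*$. Choose a noninteger $s\in(s_*/2,s_*)$ with $(1+\eps)s>s_*$. We will show that on a closed ball $K$ in a chart
\begin{equation}\label{eq:goal}
|\Delta_w^{k^2l}\Phi(x)|\ll r^{(1+\eps)s}\quad\text{for $|w|\le r$.}
\end{equation}
This contradicts the definition of $s_*$.

Fix $x\in K$, apply Lemma \ref{l:split}, and put $w_{ij}=A_{ij}(x)w$ and $y=\Phi(x)$. Write $\Delta_w^{k^2l}$ as a product of $k$ copies of $\Delta_w^{kl}$, and expand the $i$-th copy using the $i$-th identity \eqref{eq:tele}. In each monomial of the $i$-th copy, some $\Delta_{w_{ij}}$ occurs at least $l$ times. So $\Delta_w^{k^2l}$ is a sum of boundedly many operators $\cD$ of the following kind. There is a map $\sigma$ such that, for every $i$, the operator $\cD$ is a signed sum of boundedly many translates of $\Delta^l_{w_{i\sigma(i)}}$ by vectors of length at most $r^{1-O(\eps)}$. Fix such a $\cD$, and put $v=\pi_y\cD\Phi(x)$.

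Let $p$ be the Taylor polynomial of $\Phi$ at $x$ of degree $\lfloor s\rfloor$, and put $s'=\min(s,1)$. At the points involved in $\cD\Phi(x)$, we have $|\Phi-p|\le r^{s-O(\eps)}$, and both $\Phi$ and $p$ are within $r^{s'-O(\eps)}$ of $y$. Hence at these points, for $\gamma\in S^n\cup\{e\}$,
$$
f_\gamma\circ\Phi=f_\gamma\circ p+\gamma\pi_y(\Phi-p)+O(r^{s+s'-O(\eps)}).
$$
Now $\cD p=0$, and $|\cD(f_\gamma\circ p)(x)|\le r^{l-O(\eps)}$ by the bound on the $C^l$-norm of $f_\gamma$. Since $l\ge s+s'$ and $\eps$ is small, we obtain
\begin{equation}\label{eq:lin2}
\cD(f_\gamma\circ\Phi)(x)=\gamma v+O(r^{(1+\eps)s}).
\end{equation}

Next fix $i$, and put $\gamma=\gamma_{i\sigma(i)}$ and $u=w_{i\sigma(i)}$. Let $z$ be within $r^{1-O(\eps)}$ of $x$. By Lemma \ref{l:split}(ii), the points $\gamma(z+hu)$, $h=0,\dots,l$, are within $lr^{1+\eps}$ of $\gamma z$. Let $\tilde p$ be the Taylor polynomial of $\Phi$ at $\gamma z$ of degree $\lfloor s\rfloor$, in a chart from a fixed finite atlas. Then $|\Phi-\tilde p|\ll r^{(1+\eps)s}$ at these points, and so
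$$
|\Delta_u^l(\Phi\circ\alpha(\gamma))(z)|\ll r^{(1+\eps)s}+|\Delta_u^l(\tilde p\circ\alpha(\gamma))(z)|\ll r^{(1+\eps)s}+r^{l-O(\eps)}.
$$
By equivariance, $\Phi\circ\alpha(\gamma)=f_\gamma\circ\Phi$. It follows that $|\cD(f_\gamma\circ\Phi)(x)|\ll r^{(1+\eps)s}$.

Comparing with \eqref{eq:lin2}, we get $\|\gamma_{i\sigma(i)}v\|\ll r^{(1+\eps)s}$ for every $i$. By Lemma \ref{l:split}(iii), the same bound holds for $\|v\|$. By \eqref{eq:lin2} with $\gamma=e$, it holds for $|\cD\Phi(x)|$. This proves \eqref{eq:goal}.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Totally expanding actions}

In this subsection both metrics are chosen so that their volumes are the invariant probability measures.

\begin{proof}[Proof of Theorem \ref{th:1}]
For $1\le j\le\min(m,m')$ we have
$$
\chi_j^*(\alpha,\nu)+\chi_j(\beta,\nu)=\chi_{m-j}(\alpha,\nu)+\chi_j(\beta,\nu)\ge0,
$$
with equality only if $j=m=m'$. So the Main Theorem applies, and we may assume that $\Phi$ is smooth.

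Suppose that $D\Phi_x$ has rank $j\ge1$. Then $\wedge^jD\Phi_x=\zeta\otimes\theta$ with $\zeta$ and $\theta$ nonzero and decomposable. The product $\|\gamma\zeta\|\,\|\gamma\theta\|=\|\wedge^jD\Phi_{\gamma x}\|$ is bounded in $\gamma$, which forces $j=m=m'$. Thus at each point $D\Phi$ is zero or invertible.

If $\Phi$ is not constant, then $m=m'$, and $|\det D\Phi|$ is a continuous invariant function which is not identically zero. By Lemma \ref{l:gap} and the connectedness of $X$, it is constant. Hence $\Phi$ is a local diffeomorphism between closed connected manifolds, and therefore a covering. A smooth covering which is injective on a set of full measure is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\Phi$ be an isomorphism between totally expanding actions $\alpha$ and $\beta$. By Theorem \ref{th:1} it is a diffeomorphism, and $|\det D\Phi|=1$. Choose $n_0$ so that
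$$
\int(\log\|\gamma\zeta\|+\log\|\gamma\theta\|)\,d\nu^{*n_0}>2
$$
for all decomposable unit $\zeta$, $\theta$ of equal degree $0<j<m$, and take $A$ from Lemma \ref{l:drift}. Let $x$ be a point where $\varphi(D\Phi_x)$ is maximal. The terms of $\varphi$ with $j=0$ and $j=m$ vanish. If $\varphi(D\Phi_x)>0$, Lemma \ref{l:drift} would therefore give $\gamma$ with $\varphi(D\Phi_{\gamma x})>\varphi(D\Phi_x)$. Hence $\varphi(D\Phi)=0$ everywhere, and $\|D\Phi\|\le e^{Am}$.

The same $n_0$ and $A$ work for all pairs of actions $C^1$-close to $(\alpha,\beta)$, and the argument also applies to $\Phi^{-1}$. So all isomorphisms between such actions are uniformly bi-Lipschitz.

For (i), the Arzel\`a--Ascoli theorem shows that the centralizer is compact in the $C^0$-topology. If one of its elements $\Phi$ moves every point by at most $t_0$, then $|\gamma\Phi(x)-\gamma x|\le t_0$ for all $\gamma$ and $x$. Lemma \ref{l:ld}(ii) then shows that $\Phi$ is the identity. So the centralizer is also discrete, and hence finite.

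For (ii), let $\alpha_i\to\alpha$ and $\beta_i\to\beta$ in the space of totally expanding actions, and let $\Phi_i$ be an isomorphism between $\alpha_i$ and $\beta_i$. A subsequence of $(\Phi_i)$ converges uniformly to a volume-preserving homeomorphism conjugating $\alpha$ to $\beta$. So the relation is closed. The space of totally expanding actions is Polish, being open in the space of volume-preserving actions. A closed equivalence relation on a Polish space has a real-valued Borel complete invariant \cite{HKL}.
\end{proof}

\subsection{Affine actions}

We use two facts about a finitely supported random walk in an irreducible real representation of determinant one \cite[Part A, Chapter III]{BL}. First, $\frac1n\int\log\|\gamma v\|\,d\nu^{*n}$ converges, uniformly on unit vectors, to the top Lyapunov exponent, which is nonnegative. Second, by Furstenberg's theorem, this exponent is positive if the group generated is unbounded and strongly irreducible.

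\begin{proof}[Proof of Theorem \ref{th:2}]
Passing to a subgroup of finite index, we may assume that the Zariski closure of $D\alpha_0(\Gamma)$ is Zariski connected. Take $\nu$ symmetric. The exterior powers of $\Lie(G)$ and of its dual are direct sums of strongly irreducible representations of determinant one. A unit vector has a component of norm bounded below in one of the summands. Hence all the numbers $\chi_j(\alpha_0,\nu)$ and $\chi_j^*(\alpha_0,\nu)$ are nonnegative. For $j=1$ they are positive, because the group is unbounded on every summand. By lower semicontinuity, the Main Theorem applies to $\alpha=\alpha_0$ and $\beta=\alpha_1$ when $\alpha_1$ is $C^1$-close to $\alpha_0$. So we may assume that $\Phi$ is smooth.

Put $J=|\det D\Phi|$. By the constant rank theorem and Fubini's theorem, a smooth map of rank less than $m$ everywhere cannot be injective on a set of full measure. So $J$ is not identically zero. We may assume that the Jacobians of the maps $\alpha_1(s)$, $s\in S$, are at most $e^{\eta}$. Then $J(sx)\le e^{\eta}J(x)$, and the set $\{J=0\}$ is invariant.

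Choose $t_1>0$ so that the complement of $E=\{J=0\}\cup\{J\ge t_1\}$ has measure less than $\delta_0$. If $0<J(x)<t_1e^{-\eta n}$, then $x\notin E_n$. By Lemma \ref{l:gap},
$$
\vol\{0<J<t\}\ll t^{\kappa/\eta}=t^{8m}.
$$
Suppose that $J$ vanishes somewhere. Since $X$ is connected, $J$ takes the value $t/2$ for every small $t$. Since $J$ is Lipschitz, it follows that $\vol\{0<J<t\}\gg t^m$, a contradiction. Hence $\Phi$ is a covering. Being injective on a set of full measure, it is a diffeomorphism.
\end{proof}

\begin{remark}
Suppose that the Zariski closure is connected, semisimple, without compact factors, and irreducible on $\Lie(G)$, with $\dim G\ge2$. This is the case for the two families from \cite{GHS} described in the introduction. For $0<j<m$, no decomposable unit $j$-vector is invariant. By compactness, its component in the sum of the nontrivial summands of $\wedge^j\Lie(G)$ is bounded below. The two facts above then show that $\alpha_0$ is totally expanding. So Theorem \ref{th:1} applies to any two volume-preserving $C^1$-small perturbations of $\alpha_0$.
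\end{remark}

\end{document}
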